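# The Phase Boundary of Quantum Hall Ferromagnetism in the Hofstadter-Fermi-Hubbard Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Repulsive fermions in a half-filled flat Landau band form a ferromagnet, which a sufficiently dispersive band destroys. We solve this competition to leading order for the Hofstadter-Fermi-Hubbard model at filling $\nu=1$ and flux $1/q$, as $q\to\infty$. The proof treats the full many-body Hamiltonian, including band mixing, at arbitrarily large volume. The critical repulsion is $U_c=(\pi q^3/8)^{1/2}W$, where $W$ is the width of the lowest band. Above it, the ground state is exactly the saturated quantum Hall ferromagnet. At fixed $U/U_c>1$ the charge gap is asymptotically $(U-U_c^2/U)/q$, a value attained by skyrmions. Below $U_c$ the magnetization tends to zero, and the spin correlations are those of a spiral with wave number $Q/q$, where $\sin Q/Q=(U/U_c)^2$.

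*Introduction.—* Flat bands are one of the few settings in which itinerant ferromagnetism can be proved [1,2]. The Landau-level version is the quantum Hall (QH) ferromagnet, whose skyrmions carry charge [3–5]. For dispersive bands, proofs exist for specially constructed hopping matrices [6,7]. For general small perturbations of certain flat-band models, Tasaki proved stability against one spin flip [8].

Palm *et al.* [9] studied the square-lattice Hofstadter-Fermi-Hubbard model by DMRG on cylinders of width four and five. They found a QH ferromagnet at $\nu=1$ and skyrmion-like textures nearby. They also found a breakdown of ferromagnetism at large flux, sometimes with oscillating spin correlations, and left its origin open. Later simulations treated the triangular lattice and extended interactions [10,11]. Spin-wave and effective-model analyses trace the loss of narrow-band ferromagnetism to a competition between quantum geometry and dispersion [12–14]. Such analyses do not exclude that a state with many flipped spins takes over first.

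Here we prove matching upper and lower bounds on the many-body energy at small flux. They determine the phase boundary, the charge gap above it and the magnetic correlations below it. The main new tool is a sharp inequality that bounds singlet correlations by charge fluctuations in an arbitrary state.

*Model.—* Take an $L\times L$ torus, with $L\ge3q$ a multiple of $q$, and unit hopping:

$$
H=\sum_{x,y,\sigma}h_{xy}c^\dagger_{x\sigma}c_{y\sigma}+U\sum_x\hat n_{x\uparrow}\hat n_{x\downarrow},\qquad h=-\sum_{\mu=1,2}(V_\mu+V_\mu^\dagger). \tag{1}
$$

Here $V_1|x\rangle=|x+\hat1\rangle$ and $V_2|x\rangle=e^{2\pi ix_1/q}|x+\hat2\rangle$. (Ref. [9] writes the coupling as $U/2$.) The lowest band has projector $\Pi$, mean energy $\bar\varepsilon$ and $N_\phi=L^2/q$ orbitals. Let $W$ be its width on the infinite lattice and $\Delta$ the gap above it. With $E_N$ the $N$-particle ground-state energy, define

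$$
U_c=\sqrt{\pi q^3/8}\;W,\qquad \gamma=U/U_c,\qquad \Delta_c=E_{N_\phi+1}+E_{N_\phi-1}-2E_{N_\phi}.
$$

**Theorem.**

**(a)** For each $\epsilon>0$ there is a $q_0$ such that the following holds for all $q\ge q_0$, all $L$ and all $U\ge(1+\epsilon)U_c$. The ground states at $N=N_\phi$ are exactly the spin-$N/2$ multiplet filling the lowest band, and $\Delta_c$ has a positive lower bound independent of $L$.

**(b)** Fix $\gamma>1$, and let $q\to\infty$ and $L/q\to\infty$. Then

$$
\Delta_c=(1+o(1))\,\frac{U-U_c^2/U}{q}.
$$

Every ground state with $N=N_\phi\pm1$ and total spin $S$ has $N/2-S\ge(\pi/4-o(1))\,q$.

**(c)** Fix $0<\gamma<1$ and take the same limit. Let $Q_*\in(0,\pi)$ solve $\sin Q_*/Q_*=\gamma^2$. For any ground states at $N=N_\phi$, any $\xi>0$ and $\mu=1,2$,

$$
\frac{\langle \mathbf S_{\rm tot}^2\rangle}{N^2}\to0,\qquad
\frac{q^2}{L^2}\sum_x\big\langle\hat{\mathbf S}_x\cdot\hat{\mathbf S}_{x+\lfloor\xi q\rfloor\hat\mu}\big\rangle\to\frac14\cos(Q_*\xi).
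$$

The polarized energy is independent of $U$, while $H$ increases with $U$. The ferromagnet is therefore a ground state on a half-line of couplings. By (a) and (c), its endpoint is $(1+o(1))U_c$. Since $W$ is exponentially small in $q$ [15,16], part (a) covers every fixed $U>0$ at large $q$.

Below, $C$ and $c$ are positive constants. Error terms refer to $q\to\infty$ and are uniform in $L$ and in the state. *Negligible* means smaller than every power of $1/q$.

*QH Ferromagnetism at $\nu=1$.—* We use the overcomplete orbitals $\varphi_x=\sqrt q\,\Pi|x\rangle$. The operators $T_\mu=V_\mu^q$ translate by $q$ sites and commute with $h$. Every operator in the algebra generated by the $V_\mu$ commutes with magnetic translations, so it has a constant diagonal. Since $\operatorname{Tr}\Pi T^n=0$ for $n\ne0$ in $(\mathbb Z/(L/q))^2$,

$$
\frac1q\sum_x|\varphi_x\rangle\langle\varphi_x|=\Pi,\qquad \langle\varphi_x,\varphi_{x+qn}\rangle=\delta_{n,0}. \tag{2}
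$$

Put $\tau=W/8$. Section S1 shows that

$$
K:=(h-\bar\varepsilon)\Pi=\sum_{n\neq0}\varepsilon_nT^n\Pi,\qquad \sum_{n\ne0}|n|\,\big|\varepsilon_n\mp\tau\delta_{|n|,1}\big|=O(\tau/q), \tag{3}
$$

with real $\varepsilon_n=\varepsilon_{-n}$ and an irrelevant overall sign. Thus the dispersion mainly moves particles between *partners* $x$ and $x\pm q\hat\mu$.

For a unit orbital $f$, let $n_f$ and $\mathbf S_f$ be its occupation and spin. The projector $D_f=(n_f-1)^2$ detects a *defect*, meaning an empty or doubly occupied orbital. Write $D_x=D_{\varphi_x}$.

For orthonormal $f,g$, let $P_{fg}$ project on the states where both are singly occupied and form a singlet. Define $P_{xy}$ in this way from $\varphi_x$ and the normalized component of $\varphi_y$ orthogonal to $\varphi_x$.

All quantities in the theorem are invariant under magnetic translations. We therefore average any given state over them and purify the result to a vector $\psi$. Set

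$$
d=\langle D_x\rangle=d_0+d_1,\qquad F(r)=\sum_\mu\langle P_{0,r\hat\mu}\rangle .
$$

Here $d_1$ is the probability that a given orbital belongs to an *isolated pair*. This means two partners, one empty and one doubly occupied, whose other partners are all singly occupied. By (2), these occupations commute. Isolated pairs are neutral, so

$$
|N-N_\phi|\le N_\phi d_0+\langle N_\perp\rangle, \tag{4}
$$

where $N_\perp$ counts particles outside the lowest band.

We first bound band mixing. Split $c_x=a_x+b_x$ into its parts inside and outside the band. At each site, $a_\downarrow a_\uparrow=c_\downarrow c_\uparrow-c_\downarrow b_\uparrow+a_\uparrow b_\downarrow$. Cauchy–Schwarz gives

$$
\|a_\downarrow a_\uparrow\psi\|^2\le\Big(\frac1U+\frac4\Delta\Big)\Big(U\|c_\downarrow c_\uparrow\psi\|^2+\frac\Delta2\sum_\sigma\|b_\sigma\psi\|^2\Big).
$$

The left side equals $\langle D_x+n_{\varphi_x}-1\rangle/2q^2$. Define

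$$
u=\frac1q\Big(\frac1U+\frac4\Delta\Big)^{-1},\qquad G=H-\bar\varepsilon N-\frac u2(N-N_\phi).
$$

Each particle outside the band has kinetic energy at least $\bar\varepsilon+\Delta$. Summing over sites and using $u\le\Delta/4q$, we obtain

$$
\langle G\rangle\ge\frac u2N_\phi d+\langle\hat K\rangle+\frac\Delta4\langle N_\perp\rangle, \tag{5}
$$

where $\hat K$ is the second quantization of $K$.

Next we bound the superexchange gain [17]. For $y=x+qn\neq x$, let $K_{xy}=\sum_\sigma c^\dagger_{\varphi_x\sigma}c_{\varphi_y\sigma}+{\rm h.c.}$ Then $\langle\hat K\rangle=\frac12N_\phi\sum_n\varepsilon_n\langle K_{0,qn}\rangle$. The part of $K_{xy}$ acting on states with exactly one defect among $x,y$ contributes at most $4d$. The rest is $B+B^\dagger$, where $B=K_{xy}P_{xy}$ satisfies $B=D_xB$ and $B^\dagger B=4P_{xy}$. Hence

$$
|\langle K_{xy}\rangle|\le4d+4\sqrt{d\langle P_{xy}\rangle}\le C|n|\sqrt q\,d
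$$

by the rough bound (S7). The remainder in (3) therefore contributes $O(\tau dN_\phi)$.

For partners, split $B$ according to whether another partner of $x$ or $y$ holds a defect. If one does, there are defects on both sides of the matrix element, and the contribution is $O(d)$. Otherwise $B$ creates an isolated pair. The pair probabilities for the two bond directions sum to $d_1/2$, so these terms contribute at most $4\sqrt{d_1F(q)/2}$ to $\sum_\mu|\langle K_{0,q\hat\mu}\rangle|$. Thus

$$
\langle G\rangle\ge N_\phi\Big[\frac u2d-\tau\sqrt{8d_1F(q)}-C\tau d\Big]+\frac\Delta4\langle N_\perp\rangle. \tag{6}
$$

The decisive step is that singlet correlations require defects *other than* isolated pairs. It is proved in Sec. S3.

**Proposition 1 (stiffness inequality).** For every state and all integers $q^{3/4}\le r\le q$,

$$
F(r)\le\frac{\pi r^2}{q}\,d_0+o(qd). \tag{7}
$$

Put $u_c=U_c/q=\tau\sqrt{8\pi q}$, and absorb errors into $u'=u-o(u_c)\le u$. Equations (6) and (7) give

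$$
\langle G\rangle\ge N_\phi\Big[\frac{u'}2(d_0+d_1)-u_c\sqrt{d_0d_1}\Big]+\frac\Delta4\langle N_\perp\rangle . \tag{8}
$$

If $U\ge(1+\epsilon)U_c$, then $u'>u_c$ for large $q$, because $u$ increases with $U$ and $U_c/\Delta\to0$. The bracket is then at least $(u'-u_c)d/2$.

The ferromagnet has $G=0$, so every ground state at $N=N_\phi$ has $d=\langle N_\perp\rangle=0$. By (S7), each spin-independent one-body operator on the band then acts on the state as its trace. In an orthonormal basis of the band, every orbital is therefore singly occupied. Every hopping operator annihilates the state, so no two orbitals have a singlet component. The spin wave function is thus fully symmetric.

Minimizing (8) over $d_1$ and using (4) gives, for any $N$,

$$
\langle G\rangle\ge\tfrac12\big(u'-u_c^2/u'\big)\,|N-N_\phi|. \tag{9}
$$

Hence $\Delta_c\ge u'-u_c^2/u'>0$, which proves (a). For later use, minimizing (6) directly over $d_1$ gives

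$$
\langle G\rangle\ge N_\phi\Big[\frac{u'}2d_0-\frac{u_c^2}{2\pi qu'}F(q)\Big]+\frac\Delta4\langle N_\perp\rangle. \tag{10}
$$

*Comparison with Trial States.—* From now on $\gamma$ is fixed, so $u$ and $u'$ both equal $(1+o(1))U/q$. Let $\mathbf m_x$ be a unit vector field that changes by $O(1/q)$ between neighbors. Define

$$
\mathcal D_r=r^{-2}\sum_{x,\mu}|\mathbf m_{x+r\hat\mu}-\mathbf m_x|^2,\qquad M=\Pi\,(\mathbf m\cdot\boldsymbol\sigma)\,\Pi ,
$$

with $M$ acting on the lowest band tensored with spin. Section S4 proves the following.

**Proposition 2.** For large $q$, $M$ is invertible, and there is a Slater determinant with $N=N_\phi+\frac12\operatorname{Tr}\operatorname{sgn}M$ and

$$
\langle G\rangle\le\frac u{16\pi}\big[\mathcal D_1-\gamma^{-2}\mathcal D_q+o(\mathcal D_1)\big]. \tag{11}
$$

The first term is the usual QH spin stiffness. The second is an antiferromagnetic exchange between partners.

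*Skyrmions at $\nu\gtrless1$.—* Choose a smooth degree-one map $\mathbf m:\mathbb R^2\to S^2$ that is constant outside a disc and has $\int|\nabla\mathbf m|^2\le8\pi+\epsilon$. A truncated Belavin–Polyakov soliton [18] will do. Set $\mathbf m_x=\mathbf m(x/\lambda q)$. As $q\to\infty$ and then $\lambda\to\infty$, both $\mathcal D_1$ and $\mathcal D_q$ tend to $\int|\nabla\mathbf m|^2$.

Section S5 shows that the textures $\pm\mathbf m$ give the two particle numbers $N_\phi\pm1$. Since $\epsilon$ is arbitrary, (11) matches (9):

$$
\min_{N=N_\phi\pm1}\langle G\rangle=\frac u2\big(1-\gamma^{-2}+o(1)\big)\quad\text{for each sign}. \tag{12}
$$

Adding the two values gives the gap in (b).

Now take a highest-weight ground state in either sector, so that $N_\downarrow=N/2-S$. For partners, $P_{xy}\le n_{\varphi_x\downarrow}+n_{\varphi_y\downarrow}$, and hence $N_\phi F(q)\le4N_\downarrow$. Equations (4) and (10) give

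$$
\langle G\rangle\ge\frac{u'}2-\frac{2u_c^2N_\downarrow}{\pi qu'} .
$$

Comparison with (12) yields $N_\downarrow\ge(\pi/4-o(1))q$, which completes (b).

In a flat Landau level with contact repulsion, skyrmions and bare holes are degenerate [5]. The dispersion lifts this degeneracy in favor of large textures.

*Spiral ground states.—* Let $\gamma<1$ and $\Phi(Q)=Q^2/2-\gamma^{-2}(1-\cos Q)$. The global minima of $\Phi$ are $\pm Q_*$.

Take the planar texture of angle $\mathbf Q\cdot x/q$, where $\mathbf Q\to(Q_*,Q_*)$ is compatible with the torus. Conjugation by $\sigma^z$ reverses $M$, so $N=N_\phi$. By (11), a ground state satisfies

$$
\langle G\rangle\le\frac{uN_\phi}{8\pi q}\big[2\Phi(Q_*)+o(1)\big]. \tag{13}
$$

Since $\langle G\rangle\le0$ and $F\le2$, Eq. (6) shows that $d=O(1/q)$ and that $\langle N_\perp\rangle/N_\phi$ is negligible.

The function $\mathcal C_q(y)=4\langle\mathbf S_{\varphi_0}\cdot\mathbf S_{\varphi_y}\rangle$ is bounded and positive definite. For $|y|\ge q^{3/4}$ the two orbitals have negligible overlap, so $\mathcal C_q(y)=1-4\langle P_{0y}\rangle+o(1)$. By (S6), (S7) and the Arzelà–Ascoli theorem, a subsequence of $\mathcal C_q(\lfloor q\boldsymbol\xi\rfloor)$ converges for all $\boldsymbol\xi\ne0$. The limit $\mathcal C$ extends continuously to $\mathcal C(0)=1$ and is positive definite. Bochner's theorem gives a probability measure $\rho$ with

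$$
\mathcal C(\boldsymbol\xi)=\int\cos(\mathbf Q\cdot\boldsymbol\xi)\,d\rho(\mathbf Q).
$$

In particular, $F(\lfloor\xi q\rfloor)\to\frac14\sum_\mu\int(1-\cos\xi Q_\mu)\,d\rho$. Apply (7) and then let $\xi\to0$. Fatou's lemma gives $\liminf qd_0\ge\int|\mathbf Q|^2d\rho/8\pi$. Equation (10) becomes

$$
\langle G\rangle\ge\frac{uN_\phi}{8\pi q}\Big[\int\big(\Phi(Q_1)+\Phi(Q_2)\big)d\rho-o(1)\Big]. \tag{14}
$$

As in the Luttinger–Tisza method [19], comparison with (13) forces $\rho$ onto the four points $(\pm Q_*,\pm Q_*)$. Thus every subsequential limit has $\mathcal C(\xi\hat\mu)=\cos Q_*\xi$.

To pass to lattice spins, normal order $\hat{\mathbf S}_0\cdot\hat{\mathbf S}_y$ and insert $c=a+b$. Terms containing $b$ are negligible, because $\|b_{x\sigma}\psi\|^2\le\langle N_\perp\rangle/L^2$. The rest equals $\mathcal C_q(y)/4q^2$ up to a negligible error.

Finally, the total spin in the band is $q^{-1}\sum_x\mathbf S_{\varphi_x}$, and the spin outside it has mean square at most $N\langle N_\perp\rangle$. The mean of $\mathbf S_{\varphi_x}$ over the torus is an average of its means over squares of side $\lambda q$. By convexity,

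$$
\limsup\frac{4\langle\mathbf S_{\rm tot}^2\rangle}{N^2}\le\lambda^{-4}\iint_{[0,\lambda]^2\times[0,\lambda]^2}\mathcal C(\boldsymbol\xi-\boldsymbol\xi').
$$

The right side tends to $\rho(\{0\})=0$ as $\lambda\to\infty$. This proves (c).

*Conclusions and outlook.—* At small flux $1/q$, the QH ferromagnet survives until superexchange cancels its spin stiffness. To leading order, no other state preempts this instability. The leading terms of the skyrmion gap and of the spiral wave number both vanish at $U_c$, while the limiting magnetization jumps from saturation to zero.

The result is asymptotic, and no numerical value of $q_0$ is obtained. It does not locate the breakdown near flux $0.35$ seen at strong coupling in Ref. [9], although it suggests an explanation for the oscillating correlations found there. Part (c) controls distances of order $q$ and does not assert long-range order at fixed $q$. Other fluxes and finite doping are not treated.

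# Supplemental Material

## S1. The Lowest Hofstadter Band

We use three known one-particle results. Let $h(k)$ be the $q\times q$ Bloch matrix at $T_\mu=e^{ik_\mu}$.

- Uniformly in $k$, its two lowest eigenvalues are $-4+2\pi/q+o(1/q)$ and $-4+6\pi/q+o(1/q)$, and $W\le e^{-cq}$ [15]. In particular, $\Delta=(1+o(1))4\pi/q$.
- $\det(E-h(k))=\mathcal P(E)\pm2(\cos k_1+\cos k_2)$, where the polynomial $\mathcal P$ is independent of $k$ [20].
- The lowest band has Chern number $\pm1$ [21]. Equivalently [22], on the infinite lattice $\sum_{y,z}\Pi_{0y}\Pi_{yz}\Pi_{z0}(y_1z_2-y_2z_1)=\pm i/2\pi$.

**Dispersion.** Write $\mathcal P(E)=(E-E^0)\mathcal R(E)$, where $E^0$ is the lowest zero. The other $q-1$ zeros lie at distance at least $c/q$. Hence $\mathcal R(E)=\mathcal R(E^0)(1+O(1/q))$ on the disc $|E-E^0|\le q^{-3}$. This disc contains the band, so $|\mathcal R(E^0)|^{-1}=\tau(1+O(1/q))$.

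On the boundary of the disc, $|\mathcal P|$ is exponentially large. By Rouché's theorem the band energy continues analytically to $|\operatorname{Im}k_\mu|\le1$, where it equals

$$
E^0\pm2\tau(\cos k_1+\cos k_2)+O(\tau/q).
$$

The Fourier coefficients of the error are $O(\tau e^{-|n|}/q)$. Folding them onto the torus gives (3).

**Decay.** Rescale a Chebyshev polynomial of degree $O(\sqrt q)$ to the interval spanned by the upper bands, and normalize it to $1$ at $E^0$. Its modulus can be made at most $1/10$ on that interval. By Markov's inequality it is within $1/10$ of $1$ on the lowest band.

The step function on these two ranges of values has polynomial approximations with error exponentially small in the degree. By composition, $\Pi$ is within $Ce^{-cj/\sqrt q}$ of a polynomial in $h$ of degree at most $j$ that does not depend on $L$. Therefore

$$
|\Pi_{xy}|\le\min\{1/q,\;Ce^{-c|x-y|/\sqrt q}\}. \tag{S1}
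$$

At distances below $q^{0.6}$, the kernels on the torus and on the plane differ negligibly.

**Local geometry.** Put $\theta=\sqrt{\pi/q}$, $\zeta_1=1$ and $\zeta_2=-i$. We claim that there are unit vectors $e_y\perp\varphi_y$ such that, for each fixed integer $j$,

$$
\sqrt q\,\Pi V_\mu^j|y\rangle=\varphi_y+j\theta\,\zeta_\mu e_y+o(\theta). \tag{S2}
$$

The left side is $\varphi_{y+j\hat\mu}$ up to a phase.

Let $\omega(\cdot)=\operatorname{Tr}(\Pi\,\cdot)/N_\phi$. For a polynomial $O$ in the $V_\mu^{\pm1}$ we have $\|\sqrt q\,\Pi O|y\rangle\|^2=\omega(OO^\dagger)$. With $X_\mu=\operatorname{Im}V_\mu$ and $X=X_2+iX_1$,

$$
h+4=\sum_\mu|1-V_\mu|^2=XX^\dagger+\sum_\mu(1-\operatorname{Re}V_\mu)^2-i[X_1,X_2].
$$

Since $\omega(h+4)=2\pi/q+o(1/q)$, we have $\omega(V_1^aV_2^b)\to1$ for $a,b=\pm1$. The relation $[V_1^a,V_2^b]=(1-e^{2\pi iab/q})V_1^aV_2^b$ then gives $\omega(-i[X_1,X_2])=2\pi/q+o(1/q)$. The remaining terms are nonnegative, so each has expectation $o(1/q)$.

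It follows that the vectors $v_\mu=i\sqrt q\,\Pi X_\mu|y\rangle$ satisfy $v_2=-iv_1+o(\theta)$ and $\|v_\mu\|=(1+o(1))\theta$. Inversion symmetry gives $\omega(X_\mu)=0$, so $v_\mu\perp\varphi_y$. Take $e_y=v_1/\|v_1\|$. The bound $|V^j-1-ij\operatorname{Im}V|\le C_j(1-\operatorname{Re}V)$ on the unit circle proves (S2).

## S2. Singlet Correlations and Defects

Path bounds on singlet projectors are familiar for Heisenberg spins [23,24]. We need a version for overlapping fermionic orbitals, with defects in place of bond energies.

**Two orbitals.** Let $g,e$ be orthonormal, $g'=\cos\vartheta\,g+\sin\vartheta\,e$ with $0<\vartheta\le\pi/2$, and $\delta=\|D_g\psi\|+\|D_{g'}\psi\|$. Let $\mathcal T$ project on two-particle triplets in the span of $g,e$. Then

$$
\|D_e\psi\|\le\frac{C\delta}{\sin\vartheta},\qquad \|(1-\mathcal T)\psi\|\le\frac{C\delta}{\sin2\vartheta}. \tag{S3}
$$

To see this, fix the number of particles in the span.

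- With zero or four particles, $D_g=1$.
- With one particle or one hole, $D_g$ and $D_{g'}$ project on two orbital directions at angle $\vartheta$.
- On the three-dimensional space of two-particle singlets, $D_e=D_g$. The kernels of $D_g$ and $D_{g'}$ are lines at angle $2\vartheta$.
- On triplets, both left sides vanish.

Each case gives (S3). We also note that $P_{ge}\le1-\mathcal T\le D_g+D_e+P_{ge}$.

**Moving one end of a singlet.** Now let $f\perp g,e$ and $\vartheta\le1$. Put

$$
A=\sum_\sigma\big(c^\dagger_{e\sigma}c_{g\sigma}-c^\dagger_{g\sigma}c_{e\sigma}\big),\qquad R=e^{\vartheta A},\qquad \tilde A=\tanh(\vartheta A/2).
$$

Write $P=P_{fg}$ and $D=D_g$. Then $P'=P_{fg'}=RPR^\dagger$ and $D'=D_{g'}=RDR^\dagger$.

The anti-Hermitian operator $\tilde A=\vartheta A/2+O(\vartheta^3)$ is odd in $A$, so it changes the parity of $n_g$. Hence $P\tilde A=P\tilde AD$. From $R^\dagger-1=-\tilde A(R^\dagger+1)$ we obtain the exact identity

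$$
R^\dagger P'\psi-P\psi=-P\tilde A\,\big(D\psi+R^\dagger D'\psi\big). \tag{S4}
$$

In particular, $\big|\|P'\psi\|-\|P\psi\|\big|\le C\vartheta\delta$.

Take the real part of the inner product of (S4) with $R^\dagger P'\psi+P\psi$. These two summands differ by $O(\vartheta\delta)$, so

$$
\begin{aligned}
\langle P'\rangle-\langle P\rangle={}&\vartheta\operatorname{Re}\big[\langle D\psi,AP\psi\rangle+\langle D'\psi,AP'\psi\rangle\big]\\
&+O\big(\vartheta^2\delta^2+\vartheta^3\delta\|P\psi\|\big).
\end{aligned} \tag{S5}
$$

**Rough bounds.** Call $|\langle\varphi_x,\varphi_y\rangle|$ the overlap of $y$ with $x$. Suppose that lattice neighbors $y,y'$ both have overlap at most $2/3$. After orthogonalization against $\varphi_x$, their orbitals are at angle $O(\theta)$ by (S2). They have $\|D\psi\|\le C\sqrt d$ by (S3). Thus (S4) gives

$$
\big|\|P_{xy}\psi\|-\|P_{xy'}\psi\|\big|\le C\sqrt{d/q}. \tag{S6}
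$$

Define $\mathcal E_{xy}=\sum_\sigma c^\dagger_{\varphi_x\sigma}c_{\varphi_y\sigma}-\langle\varphi_y,\varphi_x\rangle$. Then

$$
\|P_{xy}\psi\|,\ \|\mathcal E_{xy}\psi\|\le C\big(1+|x-y|/\sqrt q\big)\sqrt d. \tag{S7}
$$

The first bound holds for overlap at most $1/2$, and the second for all $x,y$.

For the first, follow a shortest path from $x$ to $y$. The last site with overlap above $1/2$ has overlap at most $2/3$. There $\|P\psi\|\le C\sqrt d$ by (S3), and (S6) covers the remaining steps.

For overlap at most $1/2$, the second bound follows from the first because $\mathcal E_{xy}\mathcal T=0$. For larger overlap, $\mathcal E_{xy}$ equals $\cos\vartheta\,(n_{\varphi_x}-1)+\sin\vartheta\sum_\sigma c^\dagger_{\varphi_x\sigma}c_{e\sigma}$ up to a phase, and (S3) applies.

**Replacement rule.** Let $w,w'$ be unit combinations of boundedly many $\varphi_x$ at mutual distances $O(q)$. Suppose that their coefficients are polynomially bounded and differ negligibly. Then $\|(D_w-D_{w'})\psi\|$ is a negligible multiple of $\sqrt d$. This follows from (S7), from $n_w-1=\sum w_x\bar w_y\mathcal E_{xy}$, and from

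$$
D_w-D_{w'}=(n_w-n_{w'})(n_w-1)+(n_{w'}-1)(n_w-n_{w'}).
$$

## S3. Proof of the Stiffness Inequality

If $d=0$, then (7) follows from (S7). Otherwise put $s=\sqrt{qd}$ and $r_0=\lceil q^{3/4}\rceil$, and first take $r_0\le r\le q-r_0$.

Fix a site $y$. Let $A_\mu$ be the operator $A$ for $g=\varphi_y$ and $e=\zeta_\mu e_y$. Define

$$
\chi_\mu=P_{y-r\hat\mu,\,y}\psi,\qquad Y=A_1\chi_1+A_2\chi_2,\qquad I_r=\operatorname{Re}\langle D_y\psi,Y\rangle .
$$

By (S7), $\sum_\mu\|\chi_\mu\|^2=F(r)=O(s^2)$. By translation invariance, $I_r$ does not depend on $y$.

**Step 1: increments.** Apply (S5) with $f=\varphi_0$ to the step from $r\hat\mu$ to $(r+1)\hat\mu$. By (S1), orthogonalizing against $f$ changes the orbitals negligibly. By (S2), $\vartheta=(1+o(1))\theta$, and $A$ is within $o(1)$ of $A_\mu$ at either endpoint. The replacement rule lets us use the defect projectors of the original orbitals. Since $\theta\sqrt d\,s=O(d)$, summing over $\mu$ gives

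$$
F(r+1)-F(r)=\theta(I_r+I_{r+1})+o(d). \tag{S8}
$$

**Step 2: $\chi_\mu$ has few nearby defects.** We claim that

$$
\|(n_w-1)\chi_\mu\|=o(s) \tag{S9}
$$

when $w$ is a partner orbital of $y$ or $w=e_y$.

A partner orbital has negligible overlap with both orbitals that define $\chi_\mu$. Orthogonalize it against them to get $w'$. Then $D_{w'}$ commutes with the singlet projector, and the replacement rule gives

$$
\|(n_w-1)\chi_\mu\|\le\|D_{w'}\psi\|+o(s)\le\|D_w\psi\|+o(s).
$$

Here $\|D_w\psi\|=\sqrt d=o(s)$.

For $e_y$, fix $j\ge1$ and let $w$ be the normalized component of $\varphi_{y+j\hat1}$ orthogonal to $\varphi_y$. By (S2), $n_w-n_{e_y}=o(1)$ in norm. The same argument applies, and now (S3) gives $\|D_w\psi\|\le C\sqrt d/(j\theta)\le Cs/j$. Letting $q\to\infty$ and then $j\to\infty$ proves (S9).

**Step 3: the norm of $Y$.** With $\Theta=1-D_g$, the anticommutation relations give

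$$
\Theta A^\dagger A\Theta=\Theta\,(1-4\,\mathbf S_g\cdot\mathbf S_e),\qquad
\Theta A_1^\dagger A_2\Theta=i\,(n_{e_y}-1)\,\Theta .
$$

For orthonormal $f,g,e$, the spin $\mathbf S_e$ commutes with $P_{fg}$, and $P_{fg}\mathbf S_gP_{fg}=0$. The first identity therefore gives $P_{fg}A^\dagger AP_{fg}=P_{fg}$.

Our orbitals are orthonormal up to negligible errors. Hence $\|A_\mu\chi_\mu\|^2=\|\chi_\mu\|^2+o(s^2)$ and $\chi_\mu=\Theta\chi_\mu+o(s)$. By the second identity and (S9), the cross term in $\|Y\|^2$ is $o(s^2)$. Thus

$$
\|Y\|\le\sqrt{F(r)}+o(s).
$$

**Step 4: isolated pairs drop out.** Let $Z$ project on the states in which all four partners of $y$ are singly occupied. It commutes with $D_y$, and $\langle D_yZ\rangle\le d_0$.

For each partner orbital $w$, the commutator $[n_w,A_\mu]$ is negligible. Equation (S9) then gives $\|(1-Z)Y\|\le\sum_w\|(n_w-1)Y\|=o(s)$. Therefore

$$
I_r\le\sqrt{d_0F(r)}+o(s\sqrt d).
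$$

**Step 5: summation.** By (S8), there is a positive $\eta=o(1)$ such that

$$
F(r+1)-F(r)\le\theta\sqrt{d_0}\,\big(\sqrt{F(r)}+\sqrt{F(r+1)}\big)+\eta d .
$$

Consequently $\sqrt{F(r)+\eta qd}$ increases by at most $\theta\sqrt{d_0}+\sqrt{\eta d/q}$ per step. By (S7), $\sqrt{F(r_0)}=o(s)$. By (S6), the steps between $q-r_0$ and $q$ add only $o(s)$. Hence

$$
\sqrt{F(r)}\le r\theta\sqrt{d_0}+o(s)\qquad(r_0\le r\le q).
$$

Squaring proves Proposition 1. ∎

## S4. Energy of the Trial States

We take a Hartree–Fock texture, in the spirit of Ref. [4], and rotate it to gain the superexchange energy. Put $\Sigma=\mathbf m\cdot\boldsymbol\sigma$, $\Pi^\perp=1-\Pi$ and $\bar u=U/q$. Traces now include spin, and $\|\cdot\|_2$ is the Hilbert–Schmidt norm.

**$M$ is almost unitary.** On the band, $1-M^2=\Pi\Sigma\Pi^\perp\Sigma\Pi$. A unit vector $v$ in the band has $\|(1-V_\mu)v\|=O(q^{-1/2})$, and $\|[V_\mu,\Sigma]\|=O(1/q)$. Applying $\Sigma$ therefore raises its energy by $O(q^{-3/2})$. So $\Delta\|\Pi^\perp\Sigma v\|^2\le W+O(q^{-3/2})$, which gives $\|1-M^2\|=o(1)$.

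The projectors $\Sigma\Pi\Sigma$ and $\Pi$ have equal rank. Measuring $h$ from the top of the lowest band gives the sum-rule bound

$$
\Delta\operatorname{Tr}(1-M^2)\le\operatorname{Tr}h(\Sigma\Pi\Sigma-\Pi)=-\sum_{x,y}h_{xy}\Pi_{yx}|\mathbf m_x-\mathbf m_y|^2\le\frac2q\mathcal D_1 .
$$

With $J=\operatorname{sgn}M$, this implies

$$
\operatorname{Tr}|J-M|=\operatorname{Tr}(1-|M|)\le(1+o(1))\frac{\mathcal D_1}{4\pi}. \tag{S10}
$$

**The state.** Let $\kappa=2K/\bar u$, which has norm $O(q^{-1/2})$. Split it as $\kappa_++\kappa_-$, where $\kappa_\pm=(\kappa\pm J\kappa J)/2$. Define

$$
\Gamma=(1+\kappa_-^2)^{-1/2},\qquad J'=(J-\kappa_-)\Gamma .
$$

Since $\kappa_-$ anticommutes with $J$, the operator $J'$ is a Hermitian involution. Scaling $\kappa_-$ continuously to zero shows that $\operatorname{Tr}J'=\operatorname{Tr}J$. Fill the range of $p=(1+J')/2$. Then $N-N_\phi=\frac12\operatorname{Tr}J$, which is $O(\mathcal D_1)$ by (S10) and $\operatorname{Tr}M=0$.

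**Its energy.** Let $a\ge b$ be the eigenvalues of the spin matrix $p_x=\langle\varphi_x|p|\varphi_x\rangle$. Wick's theorem gives

$$
\langle D_x\rangle=1-a-b+2ab\le1-(a-b)\le1-\operatorname{tr}(p_x\Sigma_x).
$$

For a state within the band,

$$
\langle G\rangle=\frac{\bar u}{2q}\sum_x\langle D_x\rangle+\operatorname{Tr}Kp+\frac{\bar u-u}2(N-N_\phi).
$$

Using $\operatorname{Tr}M=\operatorname{Tr}\kappa=0$, we obtain

$$
\langle G\rangle\le\frac{\bar u}4\big[2N_\phi-\operatorname{Tr}J'(M-\kappa)\big]+o(u\mathcal D_1).
$$

Terms that anticommute with $J$ are traceless, and $|M|-J\kappa_+=1+o(1)$ in norm. Therefore

$$
\begin{aligned}
\operatorname{Tr}J'(M-\kappa)&=\operatorname{Tr}\Gamma\big(|M|-J\kappa_++\kappa_-^2\big)\\
&=\operatorname{Tr}|M|-\operatorname{Tr}J\kappa+\big(\tfrac12+o(1)\big)\|\kappa_-\|_2^2 .
\end{aligned}
$$

The spin trace gives $\operatorname{Tr}M\kappa=0$, so $\operatorname{Tr}J\kappa=o(\mathcal D_1)$ by (S10). Hence

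$$
\langle G\rangle\le\frac{\bar u}4\Big[\frac{\mathcal D_1}{4\pi}-\big(\tfrac12-o(1)\big)\|\kappa_-\|_2^2+o(\mathcal D_1)\Big]. \tag{S11}
$$

It remains to bound $\|\kappa_-\|_2$ from below. Extend $\kappa$ to the whole one-particle space as $\tilde\kappa=(2/\bar u)\sum_{n\ne0}\varepsilon_nT^n$, whose norm is also $O(q^{-1/2})$. Both $J-M$ and $\Pi^\perp\Sigma\Pi$ have Hilbert–Schmidt norm $O(\sqrt{\mathcal D_1})$. Thus

$$
2\|\kappa_-\|_2=\|[J,\kappa]\|_2\ge\|[\Sigma,\tilde\kappa]\Pi\|_2-o(\sqrt{\mathcal D_1}).
$$

By (2), different $n$ contribute orthogonally. Keeping the four terms with $|n|=1$ and using $\bar u^2=8\pi q\gamma^2\tau^2$,

$$
\|[\Sigma,\tilde\kappa]\Pi\|_2^2=\frac{8}{q\bar u^2}\sum_{n\ne0}\varepsilon_n^2\sum_x|\mathbf m_{x+qn}-\mathbf m_x|^2\ge(1-o(1))\frac{2\mathcal D_q}{\pi\gamma^2}.
$$

Cauchy–Schwarz gives $\mathcal D_q\le\mathcal D_1$, so $\|\kappa_-\|_2^2\ge\mathcal D_q/(2\pi\gamma^2)-o(\mathcal D_1)$. Inserting this in (S11) proves Proposition 2. ∎

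## S5. Charge of the Skyrmion

We verify on the lattice the relation between charge and degree known from Ref. [3]. At fixed $\lambda$ the skyrmion has $\mathcal D_1=O(1)$, so Sec. S4 gives $\operatorname{Tr}(1-M^2)^2=o(1)$. Expanding $J=M[1-(1-M^2)]^{-1/2}$ yields $\operatorname{Tr}J=-\frac12\operatorname{Tr}M^3+o(1)$, where

$$
\operatorname{Tr}M^3=2i\sum_{x,y,z}\Pi_{xy}\Pi_{yz}\Pi_{zx}\;\mathbf m_x\cdot\big[(\mathbf m_y-\mathbf m_x)\times(\mathbf m_z-\mathbf m_x)\big].
$$

A nonzero term has a site in the disc where $\mathbf m$ varies, which contains $O(q^2)$ sites. By (S1), triples of diameter greater than $\ell=q^{0.55}$ contribute negligibly.

For the other triples, expand both differences to first order. The total error is $O(q^2\,\ell^4\,q^{-3}(\ell/q)^3)=o(1)$. The leading term factors into the Chern sum of Sec. S1 and a Riemann sum for $\int\mathbf m\cdot(\partial_1\mathbf m\times\partial_2\mathbf m)=4\pi$. Hence

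$$
\operatorname{Tr}M^3\to2i\cdot\frac{\pm i}{2\pi}\cdot4\pi=\mp4 .
$$

Since $\operatorname{Tr}J$ is an integer, it equals $\pm2$ for large $q$, and so $N=N_\phi\pm1$. Replacing $\mathbf m$ by $-\mathbf m$ reverses the sign. ∎
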